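\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\tmix}{t_{\textsc{mix}}}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Mixing of critical 2D random cluster models]{A short proof of (quasi-)polynomial mixing for critical 2D random cluster models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We revisit the mixing time of Glauber dynamics for the critical random cluster (FK) model on $(\Z/n\Z)^2$, which Gheissari and Lubetzky bounded by $n^{O(\log n)}$ for every $q\in(1,4]$. Most of their argument deals with the long-range boundary conditions that appear when a block is resampled. We give a short proof in which these never arise: before a block update, each cluster not contained in the block is frozen with probability $1-1/q$, and what remains is a wired FK measure on a subgraph. Apart from textbook facts, the only inputs are Russo--Seymour--Welsh estimates. For $1<q<4$, the same proof improves the bound to $n^{O(1)}$.
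\end{abstract}

\maketitle

\section{Introduction}

Given a finite graph $G=(V,E)$ and parameters $p\in(0,1)$ and $q\geq1$, the random cluster (FK) model selects a set $\omega\subset E$ of \emph{open} edges with probability
\begin{equation}\label{eq:fk}
\pi(\omega)\propto\big(\tfrac p{1-p}\big)^{|\omega|}q^{k(\omega)}\,,
\end{equation}
where $k(\omega)$ counts the \emph{clusters}, i.e., the components of $(V,\omega)$. For integer $q$ it is a graphical representation of the $q$-state Potts model. On $\Z^2$ its critical point is $p_c(q)=\sqrt q/(1+\sqrt q)$ by~\cite{BD12}. For $q\leq4$ the transition is continuous and the critical model obeys Russo--Seymour--Welsh (RSW) estimates~\cite{DST17}.

In the heat-bath Glauber dynamics, every edge is resampled at rate $1$ from its conditional law given the other edges. The mixing time $\tmix$ is the first time at which the chain is within total variation distance $1/(2e)$ of $\pi$ from every initial state. In two dimensions, $\tmix$ is logarithmic in the side length $n$ when $p\neq p_c$~\cite{BS17}. At $p_c$, polynomial bounds are known for $q=2$~\cite{LS12,GJ18} and $q=3$~\cite{GL18}, by arguments that use the associated spin system. For general $q\in(1,4]$, Gheissari and Lubetzky~\cite{GL20} proved a quasi-polynomial bound.

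The purpose of this paper is to give a short proof of their theorem, which is the first assertion below. The second assertion comes out of the same argument and is, to our knowledge, new for non-integer $q$.

\begin{maintheorem}\label{thm:main}
For every $q\in(1,4]$ there is a constant $c=c(q)$ such that the FK Glauber dynamics on $(\Z/n\Z)^2$ at $p=p_c(q)$ satisfies $\tmix\lesssim n^{c\log n}$. If $q<4$, then in fact $\tmix\lesssim n^c$.
\end{maintheorem}

\begin{remark}
The proof gives the same two bounds on every subgraph of the torus, and on rectangles with free or wired boundary conditions. The quasi-polynomial bound of~\cite{GL20} for ``typical'' boundary conditions is recovered in Theorem~\ref{thm:bc}.
\end{remark}

\subsection{Main techniques}

We use the classical recursion that covers a box by two overlapping smaller boxes (see~\cite{Ma99}), which Lubetzky and Sly~\cite{LS12} combined with RSW estimates to treat the critical Ising model. For the FK model, conditioning on the edges outside a block wires its boundary vertices in a complicated pattern, and these wirings carry information past dual crossings. In~\cite{GL20} this is overcome by tail bounds on the number of nested boundary connections (``bridges''), modifications of boundary conditions, and a censoring scheme that keeps the boundary conditions typical at all scales. Further arguments then pass from rectangles to cylinders and to the torus. We avoid all of these steps by changing the block update.

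\subsubsection{Freezing clusters}
Instead of conditioning on the edges outside a block $B$, we freeze each cluster not contained in $B$ with probability $1-1/q$, and condition only on the frozen clusters. The other clusters not contained in $B$ are left with weight $q\cdot\frac1q=1$. Hence the remaining configuration is an FK model on a subgraph, with the complement of $B$ wired into a \emph{single} class. Measures of this kind are therefore closed under the recursion, and deleting edges only helps in the crossing estimates that we need. When $B=\emptyset$, this update is a step of the Chayes--Machta dynamics~\cite{CM98}; the underlying coloring of clusters appears already in~\cite{BGJ96}.

\subsubsection{Removing crossing clusters}
The price is that a frozen cluster may extend far into the block. However, it survives each update with probability at most $1-1/q$, and few new long clusters are created. When no long cluster is frozen, a dual crossing erases the memory of the initial state, as in~\cite{LS12}. These two observations are a drift condition and a minorization condition. We turn them into a Poincar\'e inequality by the computation of~\cite{BBCG08,TM22}. A similar two-stage analysis of a block dynamics is used in~\cite{GG26} for low-temperature Ising interfaces.

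\section{Preliminaries}

From now on $q\in(1,4]$ and $p=p_c(q)$. Constants, including those implicit in $\lesssim$ and $O(\cdot)$, depend only on $q$ unless stated otherwise. Graphs may have loops and multiple edges. For $U\subset V$, let $E(U)$ be the set of edges with at least one endpoint in $U$, and for $F\subset E$ put $F-U=F\setminus E(U)$. A path is \emph{in} $U$ if all its vertices are. We write $\mu[f]$ for the mean of $f$ under $\mu$, and $\T=(\Z/n\Z)^2$.

\subsection{The FK model}

For $Q\subset V$, let $k_Q(\omega)$ be the number of clusters contained in $Q$. For $F\subset E$, define
\begin{equation}\label{eq:piQF}
\pi_{Q,F}(\omega)\propto\big(\tfrac p{1-p}\big)^{|\omega|}q^{k_Q(\omega)}\,,\qquad\omega\subset F\,.
\end{equation}
This is the FK measure on $(V,F)$ with all of $V\setminus Q$ wired together. Thus $\pi_{V,E}$ is the measure~\eqref{eq:fk}, and $\pi_{\emptyset,F}$ is a product measure. Clusters and paths always refer to $(V,\omega)$ itself, without any wiring.

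\subsubsection*{Monotonicity and FKG}
The measures~\eqref{eq:piQF} satisfy the FKG inequality and the usual comparison between boundary conditions (see~\cite{Gr06}): for every decreasing event $A$,
\begin{equation}\label{eq:mono}
\pi_{Q,F}(A)\geq\pi_{Q',F'}(A)\qquad\text{if $Q\supset Q'$ and $F\subset F'$}\,.
\end{equation}

\subsubsection*{Domain Markov property}
We use it in the following form.

\begin{fact}\label{fact:markov}
Let $U\subset V$, and suppose that no edge of $\sigma\subset F\cap E(U)$ has an endpoint in $Q\setminus U$. Under $\pi_{Q,F}$, given $\omega\cap E(U)=\sigma$, the law of $\omega\setminus\sigma$ is $\pi_{Q,F-U}$.
\end{fact}

Indeed, for $\omega'\subset F-U$ we have $k_Q(\sigma\cup\omega')=k_{Q\cap U}(\sigma)+k_{Q\setminus U}(\omega')$, which differs from $k_Q(\omega')=|Q\cap U|+k_{Q\setminus U}(\omega')$ by a constant.

\subsubsection*{RSW estimates}
For a rectangle $S\subset\Z^2$, let $\pi^1_S$ be the wired measure on subsets of $E(S)$, given by the weights~\eqref{eq:piQF} with $Q=S$. If $S$ is a rectangle in $\T$ with fewer than $n$ rows and fewer than $n$ columns, then $\pi_S^1$ is also the marginal of $\pi_{S,E}$ on $E(S)$. A path \emph{traverses} $S$ if it joins the column just left of $S$ to the column just right of $S$, and all its other vertices are in $S$. Let $\Lambda_r=\{-r,\dots,r\}^2$.

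\begin{theorem}[\cite{DST17}]\label{thm:rsw}
There exists $\delta=\delta(q)>0$ with the following properties.
\begin{enumerate}
\item[(a)] For every integer $r\geq0$, with $\pi^1_{\Lambda_{2r}}$-probability at least $\delta$, no open path joins $\Lambda_r$ to the complement of $\Lambda_{2r}$.
\item[(b)] If $q<4$ and $S$ has $a$ columns and at most $23a$ rows, then with $\pi^1_S$-probability at least $\delta$, no open path traverses $S$.
\end{enumerate}
\end{theorem}

These are the standard estimates in dual form, since the planar dual of $\pi^1_S$ is the critical free measure on a rectangle. Part~(a) is the lower bound on the probability of a circuit in an annulus, which follows from~\cite[Theorems~3 and~4]{DST17} and FKG. Part~(b) is the lower bound on the probability of crossing a rectangle with free boundary~\cite[Theorem~7]{DST17}; see~\cite[Theorem~1.2]{DMT21} for a statement uniform in the aspect ratio.

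\subsection{Poincar\'e inequalities and mixing times}

Let $\nabla_ef(\omega)=f(\omega\cup\{e\})-f(\omega\setminus\{e\})$. Define $\gamma(Q)$ as the least constant such that
\begin{equation}\label{eq:gamma}
\Var_{\pi_{Q,F}}(f)\leq\gamma(Q)\sum_{e\in F}\pi_{Q,F}\big[(\nabla_ef)^2\big]\qquad\text{for all $F\subset E$ and all $f$}\,.
\end{equation}
Then
\begin{equation}\label{eq:compare}
\gamma(\emptyset)\leq1\qquad\text{and}\qquad\gamma(Q)\leq q^{|Q\triangle Q'|}\,\gamma(Q')\,.
\end{equation}
The first bound is the Efron--Stein inequality. The second holds because $\Var_\mu(f)=\min_a\mu[(f-a)^2]$ and the maximum of $\pi_{Q,F}/\pi_{Q',F}$ is at most $q^{|Q\triangle Q'|}$ times its minimum.

Given the other edges, an edge of $F$ is open with probability $p$ or $p/(p+q(1-p))$. So the sum in~\eqref{eq:gamma} is within a constant factor of the Dirichlet form of the Glauber dynamics for $\pi_{Q,F}$, whose inverse spectral gap is therefore $O(\gamma(Q))$. Also, every configuration has probability at least $e^{-O(|E|)}$. By~\cite[Theorem~20.6]{LPW09}, this dynamics has
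\begin{equation}\label{eq:tmix}
\tmix\lesssim|E|\,\gamma(Q)\,.
\end{equation}

\section{Equilibrium estimates}

The recursion uses the geometry of the graph only through the following notion.

\begin{definition}[splitting]\label{def:split}
Let $L,M,R$ be disjoint subsets of $Q\subset V$ such that every path in $Q$ from $L$ to $R$ meets $M$. A \emph{crossing} is a path in $Q$ from $M$ to $L\cup R$. Let $N(\omega)$ be the number of clusters that contain an open crossing. For $m\geq1$, we call $(L,M,R)$ a \emph{splitting of $Q$ of cost $m$} if
\begin{equation}\label{eq:cost}
\pi_{Q\setminus L,F}[N]\leq m\quad\text{and}\quad\pi_{Q\setminus L,F}(N=0)\geq e^{-m}\qquad\text{for all $F\subset E$}\,.
\end{equation}
\end{definition}

A \emph{box} is a set $I\times J\subset\T$, where $I$ and $J$ are sets of consecutive residues modulo~$n$. In particular, cylinders and $\T$ itself are boxes.

\begin{proposition}\label{prop:split}
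Every box $Q=I\times J$ with $\max\{|I|,|J|\}\geq16$ has a splitting of cost $O(\log n)$ in which $Q\setminus L$ and $Q\setminus R$ are boxes with at most $\frac78|Q|$ vertices. If $q<4$ and $Q\neq\T$, the cost can be taken to be $O(1)$.
\end{proposition}

The proof rests on a standard exploration argument (compare~\cite[\S3.4]{GL20}).

\begin{lemma}\label{lem:explore}
Let $\Gamma$ be a set of paths, and let $N_\Gamma$ count the clusters that contain an open path from $\Gamma$. If $\pi_{S,E}(N_\Gamma=0)\geq\delta$, then for all $B\supset S$ and $F\subset E$,
\[
\pi_{B,F}(N_\Gamma=0)\geq\delta\qquad\text{and}\qquad\pi_{B,F}[N_\Gamma]\leq1/\delta\,.
\]
\end{lemma}

\begin{proof}
The first bound is~\eqref{eq:mono}. For the second, reveal the clusters of the vertices in a fixed order, stopping once $j$ clusters counted by $N_\Gamma$ have been found. If this happens and $U$ is the union of the revealed clusters, then the rest of the configuration has law $\pi_{B,F-U}$ by Fact~\ref{fact:markov}. By the first bound, it contains no path from $\Gamma$ with probability at least $\delta$. Hence $\pi_{B,F}(N_\Gamma\geq j)\leq(1-\delta)^j$ by induction, and we sum over $j\geq1$.
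\end{proof}

\begin{proof}[\textbf{\emph{Proof of Proposition~\ref{prop:split}}}]
By symmetry, assume $I=\{0,\dots,\ell-1\}$ and $J=\{0,\dots,\ell'-1\}$ with $\ell\geq\ell'$. Let $s=\lfloor\ell/8\rfloor\geq2$, so that $\ell'\leq8s+7\leq23(s-1)$. For $(x,y)\in Q$, put $h(x,y)=x$ if $\ell<n$, and $h(x,y)=\min\{x,n-x\}$ if $\ell=n$. Set
\[
L=\{h\leq s\}\,,\qquad M=\{h=2s\}\,,\qquad R=\{h\geq3s\}\,.
\]
Along a path in $Q$ the function $h$ changes by at most $1$ per step, so $M$ separates $L$ from $R$. The sets $Q\setminus L$ and $Q\setminus R$ are boxes with at most $\ell-s-1$ and $6s$ columns, respectively, and both numbers are at most $\frac78\ell$.

Suppose we find sets of paths $\Gamma_1,\dots,\Gamma_k$ and sets $S_1,\dots,S_k\subset Q\setminus L$ such that $\pi_{S_i,E}(N_{\Gamma_i}=0)\geq\delta$ and every crossing has a subpath in some $\Gamma_i$. Then $N\leq\sum_iN_{\Gamma_i}$, so Lemma~\ref{lem:explore} and FKG give
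\[
\pi_{Q\setminus L,F}[N]\leq k/\delta\qquad\text{and}\qquad\pi_{Q\setminus L,F}(N=0)\geq\delta^k\geq e^{-k/\delta}\,.
\]
The cost is then $k/\delta$, and it remains to find such sets with $k$ small.

For $v=(x,y)\in M$, let
\[
d(v)=\min\{y,\ell'-1-y\}\,,\qquad r(v)=\big\lfloor\tfrac13\min\{d(v),s\}\big\rfloor\,,\qquad S_v=v+\Lambda_{2r(v)}\,,
\]
and let $\Gamma_v$ be the set of paths from $v+\Lambda_{r(v)}$ to the complement of $S_v$. Theorem~\ref{thm:rsw}(a) applies to each pair $(S_v,\Gamma_v)$. Since $S_v\subset Q\setminus(L\cup R)$, every crossing that starts in $v+\Lambda_{r(v)}$ belongs to $\Gamma_v$. Now $M$ consists of one or two columns, and $r(v)+1\gtrsim d(v)+1$ because $\ell'\lesssim s$. So for each $j\geq0$, a bounded number of the squares $v+\Lambda_{r(v)}$ cover $\{w\in M:2^j\leq d(w)+1<2^{j+1}\}$. Thus $k=O(\log n)$ of them cover $M$.

If $q<4$ and $Q\neq\T$, then $\ell'<n$, and $Q\setminus(L\cup M\cup R)$ consists of $k\leq4$ rectangles $S_i$ with $s-1$ columns and $\ell'$ rows. Every crossing has a subpath that traverses one of them. Let $\Gamma_i$ be the set of paths traversing $S_i$, and apply Theorem~\ref{thm:rsw}(b).
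\end{proof}

\section{Dynamical tools}

In this section $G$ is an arbitrary finite graph. Fix $Q\subset V$ and $F\subset E$, and write $\pi=\pi_{Q,F}$.

\subsection{Block updates with frozen clusters}

\begin{definition}[block update]\label{def:update}
For $B\subset Q$, the Markov kernel $P_B$ acts on $\omega\subset F$ as follows.
\begin{enumerate}
\item Independently freeze, with probability $1-1/q$, each cluster that is contained in $Q$ but not in $B$. Let $Z$ and $\eta$ be the sets of vertices and of open edges of the frozen clusters.
\item Sample $\omega'\sim\pi_{B,F-Z}$ and move to $\eta\cup\omega'$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:update}
The kernel $P_B$ is reversible with respect to $\pi$. If $X_0\sim\pi$ and $X_1\sim P_B(X_0,\cdot)$, then for every $f$,
\[
\cE_B(f):=\tfrac12\E\big[(f(X_0)-f(X_1))^2\big]\leq\gamma(B)\sum_{e\in F}\pi\big[(\nabla_ef)^2\big]\,.
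\]
\end{lemma}

\begin{proof}
Fix an outcome $(Z,\eta)$ of the first step, consisting of $j$ clusters. The configurations that can produce it are exactly the $\omega=\eta\cup\omega'$ with $\omega'\subset F-Z$. The joint probability of such an $\omega$ and this outcome is proportional to
\[
\big(\tfrac p{1-p}\big)^{|\omega|}q^{k_Q(\omega)}\big(1-\tfrac1q\big)^j\big(\tfrac1q\big)^{k_Q(\omega)-k_B(\omega)-j}=(q-1)^j\big(\tfrac p{1-p}\big)^{|\eta|+|\omega'|}q^{k_B(\omega)}\,.
\]
Since $k_B(\omega)=k_B(\omega')-|Z\cap B|$, the conditional law of $X_0\setminus\eta$ given $(Z,\eta)$ is $\pi_{B,F-Z}$. Thus $X_0$ and $X_1$ are i.i.d.\ given $(Z,\eta)$. This proves reversibility, and shows that $\cE_B(f)=\E[\Var(f(X_0)\mid Z,\eta)]$. Now apply~\eqref{eq:gamma} for $\pi_{B,F-Z}$ to the function $\omega'\mapsto f(\eta\cup\omega')$, enlarge the sum to all $e\in F$, and take expectations.
\end{proof}

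\subsection{A two-block inequality}

\begin{proposition}\label{prop:two-block}
There exists $C=C(q)$ such that, if $(L,M,R)$ is a splitting of $Q$ of cost $m$, then
\[
\gamma(Q)\leq e^{Cm}\max\{\gamma(Q\setminus L),\gamma(Q\setminus R)\}\,.
\]
\end{proposition}

\begin{proof}
Let $P_1=P_{Q\setminus L}$ and $P_2=P_{Q\setminus R}$, with Dirichlet forms $\cE_1$ and $\cE_2$ as in Lemma~\ref{lem:update}.

\smallskip
\noindent\emph{Drift.} In a step of $P_1$, each cluster counted by $N(\omega)$ is frozen with probability at most $1-1/q$. The resampled part has law $\pi_{Q\setminus L,F-Z}$, so by~\eqref{eq:cost} it contributes at most $m$ such clusters on average. Hence
\begin{equation}\label{eq:drift}
P_1N\leq(1-1/q)N+m\,.
\end{equation}

\smallskip
\noindent\emph{Minorization.} We claim that there is a probability measure $\mu$ such that
\begin{equation}\label{eq:minor}
P_1P_2(\omega,\cdot)\geq e^{-m}q^{-N(\omega)}\mu(\cdot)\qquad\text{for all $\omega\subset F$}\,.
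\end{equation}
Let $U(\omega)\supset R$ be the set of vertices joined to $R$ by an open path in $Q$, and let $\rho(\omega)=\omega\cap E(U(\omega))$. The clusters contained in $Q$ that meet $R$ are the same in $\omega$ and in $\rho(\omega)$, so $P_2(\omega,\cdot)=P_2(\rho(\omega),\cdot)$. Let $\Sigma$ be the set of values $\sigma$ of $\rho$ for which $U(\sigma)\cap M=\emptyset$. Fix $\sigma\in\Sigma$ and put $U=U(\sigma)$. The event $\{\rho=\sigma\}$ says exactly that the set of open edges in $E(U)$ is $\sigma$, and no edge of $\sigma$ has an endpoint in $Q\setminus U$.

A cluster frozen by $P_1$ lies in $Q$ and meets $L$, so if it meets $M$ then it is counted by $N(\omega)$. Therefore $Z\cap M=\emptyset$ with probability at least $q^{-N(\omega)}$. Fix an outcome $(Z,\eta)$ with this property. Then $E(Z)\cap E(U)=\emptyset$, as otherwise a path in $Q\setminus M$ would join $L$ to $R$. Let $\nu=\pi_{Q\setminus L,F}$, and let $A$ be the event that no edge of $E(Z)$ is open, so that the resampled configuration $\omega'$ has law $\nu(\cdot\mid A)$. By Fact~\ref{fact:markov} and~\eqref{eq:mono},
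\[
\nu(A\mid\rho=\sigma)=\pi_{Q\setminus L,F-U}(A)\geq\nu(A)\,,\qquad\text{that is,}\qquad\nu(\rho=\sigma\mid A)\geq\nu(\rho=\sigma)\,.
\]
Adding $\eta\subset E(Z)$ to $\omega'$ does not affect the event $\{\rho=\sigma\}$. Consequently,
\[
P_1P_2(\omega,\cdot)\geq q^{-N(\omega)}\sum_{\sigma\in\Sigma}\nu(\rho=\sigma)\,P_2(\sigma,\cdot)\,.
\]
The sum is a measure that does not depend on $\omega$, and its mass is $\nu(\rho\in\Sigma)\geq\nu(N=0)\geq e^{-m}$. This proves~\eqref{eq:minor}.

\smallskip
\noindent\emph{Poincar\'e inequality.} Given $f$, subtract a constant so that $\mu[f]=0$. Then $\mu[(a-f)^2]\geq a^2$ for every real $a$. Let $X_0\sim\pi$, and obtain $X_1$ and $X_2$ by applying $P_1$ and then $P_2$. By~\eqref{eq:minor},
\begin{equation}\label{eq:local}
e^{-m}\pi\big[q^{-N}f^2\big]\leq\E\big[(f(X_0)-f(X_2))^2\big]\leq4\cE_1(f)+4\cE_2(f)\,.
\end{equation}
Next, let $\psi=N+qm$. The pair $(X_0,X_1)$ is exchangeable, and
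\[
2f(X_0)f(X_1)\leq f(X_0)^2\frac{\psi(X_1)}{\psi(X_0)}+f(X_1)^2\frac{\psi(X_0)}{\psi(X_1)}\,.
\]
Taking expectations and using~\eqref{eq:drift}, we get
\[
\cE_1(f)=\pi[f^2]-\E[f(X_0)f(X_1)]\geq\pi\Big[f^2\,\frac{\psi-P_1\psi}{\psi}\Big]\geq\frac1q\,\pi\Big[f^2\,\frac{N-qm}{N+qm}\Big]\,.
\]
The last fraction is at least $\frac12-\frac32\mathbf 1\{N\leq3qm\}$, and the indicator is at most $q^{3qm-N}$. Together with~\eqref{eq:local}, this gives
\[
\Var_\pi(f)\leq\pi[f^2]\leq2q\,\cE_1(f)+12\,q^{3qm}e^m\big(\cE_1(f)+\cE_2(f)\big)\,.
\]
Bound $\cE_1$ and $\cE_2$ by Lemma~\ref{lem:update}. As $m\geq1$ and $F$ was arbitrary, the proposition follows.
\end{proof}

\section{Proof of main result}

\subsection{Mixing on the torus}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:main}}}]
By Propositions~\ref{prop:split} and~\ref{prop:two-block}, for every box $Q$ with a side of length at least $16$ there is a box $Q'$ with
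\[
|Q'|\leq\tfrac78|Q|\qquad\text{and}\qquad\gamma(Q)\leq n^{O(1)}\gamma(Q')\,.
\]
Starting from $\T$, after $O(\log n)$ such steps we reach a box with at most $15^2$ vertices, for which $\gamma\leq q^{225}$ by~\eqref{eq:compare}. Hence $\gamma(\T)\leq n^{O(\log n)}$. If $q<4$, every step after the first loses only a constant factor, so $\gamma(\T)\leq n^{O(1)}$. Both assertions now follow from~\eqref{eq:tmix}.
\end{proof}

\subsection{Mixing under other boundary conditions}

Let $\Lambda\subset\Z^2$ be a rectangle with sides of length at most $n$, where $n\geq2$. A boundary condition $\xi$ is a partition of its boundary vertices, and the corresponding FK measure is~\eqref{eq:fk} on the graph $G$ obtained by contracting each class of $\xi$ to a vertex. The typical boundary conditions of~\cite{GL20} have $O(\log n)$ bridges over each boundary edge and $O(\log n)$ classes meeting more than one side. The next statement therefore contains~\cite[Theorem~5.4]{GL20}.

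\begin{theorem}\label{thm:bc}
Suppose that for each row and each column of $\Lambda$, at most $K\log n$ classes of $\xi$ have vertices strictly on both sides of it. Then $\tmix\lesssim n^{c\log n}$ for some $c=c(q,K)$.
\end{theorem}

\begin{proof}
View the vertices of $G$ as subsets of $\Lambda$. For a rectangle $Q\subset\Lambda$, let $[Q]$ be the set of vertices of $G$ contained in $Q$. If $Q$ has a side of length at least $16$, define $L,M,R\subset Q$ as in the proof of Proposition~\ref{prop:split}, with $h(x,y)=x$. Let $W$ be the set of classes of $\xi$ that meet the column of $\Lambda$ containing $M$, or have vertices on both sides of it. Then $|W|\leq K\log n+2$.

Let $L',M',R'$ be the sets of vertices in $[Q]\setminus W$ that meet $L,M,R$, respectively. By the choice of $W$, these sets are disjoint and $M'$ separates $L'$ from $R'$ in $[Q]\setminus W$. The squares $S_v$ with $v\in M'$ contain no boundary vertex of $\Lambda$. So the covering argument of Proposition~\ref{prop:split} applies unchanged, and $(L',M',R')$ is a splitting of $[Q]\setminus W$ of cost $O(\log n)$. Its two blocks are $[Q\setminus L]\setminus W$ and $[Q\setminus R]\setminus W$. By Proposition~\ref{prop:two-block} and~\eqref{eq:compare},
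\[
\gamma([Q])\leq q^{2|W|}\,n^{O(1)}\max\big\{\gamma([Q\setminus L]),\gamma([Q\setminus R])\big\}\,.
\]
Iterating from $Q=\Lambda$ as before, and applying~\eqref{eq:tmix}, completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBCG08}
D.~Bakry, F.~Barthe, P.~Cattiaux, and A.~Guillin.
A simple proof of the Poincar\'e inequality for a large class of probability measures including the log-concave case.
\emph{Electron. Commun. Probab.}, 13:60--66, 2008.

\bibitem{BD12}
V.~Beffara and H.~Duminil-Copin.
The self-dual point of the two-dimensional random-cluster model is critical for $q\geq1$.
\emph{Probab. Theory Related Fields}, 153:511--542, 2012.

\bibitem{BS17}
A.~Blanca and A.~Sinclair.
Random-cluster dynamics in $\Z^2$.
\emph{Probab. Theory Related Fields}, 168:821--847, 2017.

\bibitem{BGJ96}
B.~Bollob\'as, G.~Grimmett, and S.~Janson.
The random-cluster model on the complete graph.
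\emph{Probab. Theory Related Fields}, 104:283--317, 1996.

\bibitem{CM98}
L.~Chayes and J.~Machta.
Graphical representations and cluster algorithms II.
\emph{Physica A}, 254:477--516, 1998.

\bibitem{DMT21}
H.~Duminil-Copin, I.~Manolescu, and V.~Tassion.
Planar random-cluster model: fractal properties of the critical phase.
\emph{Probab. Theory Related Fields}, 181:401--449, 2021. arXiv:2007.14707.

\bibitem{DST17}
H.~Duminil-Copin, V.~Sidoravicius, and V.~Tassion.
Continuity of the phase transition for planar random-cluster and Potts models with $1\leq q\leq4$.
\emph{Comm. Math. Phys.}, 349:47--107, 2017. arXiv:1505.04159.

\bibitem{GG26}
S.~Ganguly and R.~Gheissari.
Polynomial mixing for 2D Ising with plus boundary conditions.
Preprint, arXiv:2611.31180, 2026.

\bibitem{GL18}
R.~Gheissari and E.~Lubetzky.
Mixing times of critical two-dimensional Potts models.
\emph{Comm. Pure Appl. Math.}, 71:994--1046, 2018.

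\bibitem{GL20}
R.~Gheissari and E.~Lubetzky.
Quasi-polynomial mixing of critical two-dimensional random cluster models.
\emph{Random Structures Algorithms}, 56:517--556, 2020. arXiv:1611.01147.

\bibitem{Gr06}
G.~Grimmett.
\emph{The Random-Cluster Model}.
Springer, 2006.

\bibitem{GJ18}
H.~Guo and M.~Jerrum.
Random cluster dynamics for the Ising model is rapidly mixing.
\emph{Ann. Appl. Probab.}, 28:1292--1313, 2018.

\bibitem{LPW09}
D.~A. Levin, Y.~Peres, and E.~L. Wilmer.
\emph{Markov Chains and Mixing Times}.
Amer. Math. Soc., 2009.

\bibitem{LS12}
E.~Lubetzky and A.~Sly.
Critical Ising on the square lattice mixes in polynomial time.
\emph{Comm. Math. Phys.}, 313:815--836, 2012.

\bibitem{Ma99}
F.~Martinelli.
Lectures on Glauber dynamics for discrete spin models.
In \emph{Lectures on Probability Theory and Statistics (Saint-Flour, 1997)}, Lecture Notes in Math. 1717, pages 93--191. Springer, 1999.

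\bibitem{TM22}
A.~Taghvaei and P.~G. Mehta.
On the Lyapunov Foster criterion and Poincar\'e inequality for reversible Markov chains.
\emph{IEEE Trans. Automat. Control}, 67, 2022. arXiv:2005.08145.

\end{thebibliography}

\end{document}
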